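\documentclass[letterpaper]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HHH}{\mathrm{HHH}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
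\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\title{Khovanov--Rozansky homology of powers of the full twist\\ for arbitrary Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that, for every Weyl group, the Khovanov--Rozansky homology of each positive power of the full twist is concentrated in even homological degrees. In Hochschild degree zero we compute it completely, in terms of the symbolic powers of the ideal of the doubled reflection arrangement. This extends theorems of Elias--Hogancamp, Hogancamp and Gorsky--Hogancamp from symmetric groups to all Lie types.

\paragraph{Mathematics Subject Classification 2020}
Primary: 20C08, 57K18. Secondary: 14M15, 34M40.
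\end{abstract}

\section{Introduction}

If $W$ is a Weyl group, each element $\beta$ of its braid group determines a complex $F(\beta)$ of Soergel bimodules over a polynomial ring $R$, well defined up to homotopy \cite{rouquier}. Applying Hochschild cohomology to each term and then taking cohomology gives a triply graded vector space $\HHH(\beta)$, the Khovanov--Rozansky homology of $\beta$. For symmetric groups it is, up to a shift, an invariant of the link obtained by closing the braid \cite{khovanov}. It is easy to define and hard to compute, and most computations for infinite families rest on showing that it vanishes in every other homological degree.

The basic case is that of the full twist $\FT$, the square of the positive lift of the longest element of $W$. For symmetric groups, Elias and Hogancamp \cite{eh} proved that $\HHH(\FT)$ is even, and Hogancamp \cite{hogancamp} did the same for all positive powers. Hogancamp and Mellit \cite{hm} went on to treat all positive torus links. Combining parity with the work of Haiman \cite{haiman}, Gorsky and Hogancamp \cite{gh} described $\HHH(\FT^k)$ by the $k$th power of the ideal of the big diagonal in $(\CC^2)^n$. This is one of the main bridges between link homology and Hilbert schemes.

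The proofs of parity use a recursion which removes one strand at a time, and no such recursion is known for a general root system. There is nevertheless a predicted answer. The conjecture of Oblomkov, Rasmussen and Shende \cite{ors} relates link homology to affine Springer fibers. Goresky, Kottwitz and MacPherson \cite{gkm} and Kivinen \cite{kivinen} computed the homology of the affine Springer fibers corresponding to $\FT^k$ in every type: it is even, and is given by symbolic powers of the analogous ideal. The problem is to show that Soergel bimodules give the same answer. Our first result settles the question of parity.

\begin{theorem*}[\ref{thm:main}]
Let $W$ be a Weyl group and let $k\geq 1$. Then $\HHH(\FT^k)$ vanishes in all odd homological degrees.
\end{theorem*}

Our second result is the predicted formula in Hochschild degree zero. Here $R$ is the polynomial ring on the weights, $R^\vee$ is the polynomial ring on the coweights, and $d$ is the number of positive roots. Consider the bigraded ideal
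\[
J^{(k)}=\bigcap_{\alpha>0}(\alpha,\alpha^\vee)^k\subseteq R\otimes R^\vee .
\]

\begin{theorem*}[\ref{thm:ideal}]
Let $W$ be a Weyl group and let $k\geq1$. There is an isomorphism of $R$-modules
\[
H^*\bigl(\Hom_{R\otimes R}(R,F(\FT^k))\bigr)\cong J^{(k)}/R^\vee_+J^{(k)}
\]
under which bidegree $(a,b)$ on the right corresponds to homological degree $2b$ and internal degree $2(kd+a-b)$.
\end{theorem*}

We know of no earlier proof of either statement outside of type $A$ and groups of small rank. Our argument is uniform and does not use the type $A$ results.

The proof has three steps, each with its own precedents. First we control $\HHH(\FT^k)$ by the equivariant cohomology of a variety $\cS_k$ of Stokes data. This geometric model is due to Webster--Williamson \cite{ww} and Trinh \cite{trinh}; see also \cite{stz,gl}. Next we identify an infinite abelian cover of $\cS_k$, up to a contractible factor, with a space of irregular connections on $\PP^1$, and stratify that space by the type of the underlying bundle. The identification comes from Boalch's classification of connections. Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{bbamy} have compared such spaces of connections with affine Springer fibers and conjectured a Riemann--Hilbert isomorphism for all slopes, and our stratification imitates \cite{gkm-purity}.

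Finally we descend from the cover. Its cohomology is a module in two sets of variables $x$ and $y$. The stratification controls the fiber at $x=0$, whereas we need the fiber at $y=0$. We pass from one to the other along a pencil, using an operator which acts as $\sum x_i\partial/\partial y_i$. Such an operator appears for symmetric groups in work of Gorsky, Hogancamp and Mellit \cite{ghm}, and related flatness statements for affine Springer fibers are in \cite{kivinen,bl}.

In positive Hochschild degrees we obtain parity but no closed formula, and the method says nothing about noncrystallographic groups. We comment on what remains in Section~\ref{sec:towards}.

\section{Preliminaries on Soergel bimodules and weights}

Throughout, $G$ is a simply connected semisimple complex group of rank $r$ with Weyl group $W$. We fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, and write $L$ for the cocharacter lattice of $T$. Cohomology has rational coefficients. We set $R=H^*_T(\mathrm{pt})$, with the weights in degree $2$, and $R^\vee=\Sym(L\otimes\QQ)$.

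For a $T$-variety $X$ we put $H^j_{T,c}(X)=H^j_c(E_m\times^TX)$, where $E_m=(\CC^m\setminus0)^r$ and $m$ is large relative to $j$. We use Saito's formalism of mixed Hodge modules \cite{saito}. In particular, the spectral sequences in this section are spectral sequences of mixed Hodge structures. We write $\gr$ for the associated graded of the weight filtration.

\begin{definition}
A $T$-variety $X$ is \emph{pure} if $H^j_c(X)$ vanishes for odd $j$ and has weight $j$ for even $j$.
\end{definition}

In this case the spectral sequence $R\otimes H^*_c(X)\Rightarrow H^*_{T,c}(X)$ degenerates. So $H^*_{T,c}(X)$ has the same two properties and is free over $R$.

For a simple reflection $s$ let $F_s$ be the complex $R\otimes_{R^s}R\to R$ given by multiplication, placed in degrees $0$ and $1$. For a positive braid $\beta=s_1\cdots s_\ell$ we set $F(\beta)=F_{s_1}\otimes_R\cdots\otimes_RF_{s_\ell}$. Its term in degree $p$ is the sum, over subsets $I\subseteq\{1,\dots,\ell\}$ with $|I|=\ell-p$, of the bimodules $B_I=\bigotimes_{i\in I}R\otimes_{R^{s_i}}R$. The part of $\HHH(\beta)$ in \emph{homological degree} $p$ is $H^p(\HH^*(F(\beta)))$. Up to regrading, Hochschild homology and cohomology of $R$-bimodules are isomorphic functors, so we may use either.

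Let $\pi\colon P_{s_1}\times^B\cdots\times^BP_{s_\ell}/B\to G/B$ be the Bott--Samelson map. Let $X_I$ be the smooth closed subvariety of its source on which the $i$th coordinate lies in $B$ for all $i\notin I$. It is standard that $H^*_T(X_I)=B_I$, with the right action given by the Chern classes of line bundles on $G/B$, and that the restriction maps give the differential of $F(\beta)$.

We will meet several families $V_I$ obtained by pulling back the $X_I$ along an equivariant map. For such a family, let $C(V)$ be the complex with $\bigoplus_{|I|=\ell-p}H^*_{T,c}(V_I)$ in degree $p$. Let $V^\circ$ be the complement, in the largest $V_I$, of all the others.

\begin{lemma}\label{lem:cube}
If every $V_I$ is pure, then the part of $H^p(C(V))$ in internal degree $j$ is $\gr_jH^{p+j}_{T,c}(V^\circ)$, compatibly with the action of $R$. It vanishes for odd $j$.
\end{lemma}

\begin{proof}
The Mayer--Vietoris spectral sequence for $H^*_{T,c}(V^\circ)$ has $C(V)$ as its first page. The term $E_1^{p,j}$ has weight $j$ and vanishes for odd $j$, so all later differentials are zero.
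\end{proof}

\begin{lemma}\label{lem:cells}
Let $U'$ be the unipotent radical of a Borel subgroup containing $T$. Then $X_I\cap\pi^{-1}(U'B/B)$ is pure. If $U'=U^-$, its complement in $X_I$ is pure too.
\end{lemma}

\begin{proof}
The orbit $U'B/B$ is the attracting cell of the base point for a suitable regular cocharacter. This cocharacter has finitely many fixed points on the smooth projective variety $X_I$. Both sets are therefore locally closed unions of Bia\l ynicki-Birula cells, and so are paved by affine spaces.
\end{proof}

With $B'$ ranging over the Borel subgroups of $G$, define
\[
Y_I=\{(x,g)\in X_I\times G\mid\pi(x)=gB\},\qquad
Z_I=\{(x,g,B')\mid (x,g)\in Y_I,\ g\in B'\}.
\]
The group $B$ acts by translation on $x$ and by conjugation on $g$ and $B'$. Taking the image of $g$ in the reductive quotient of $B'$ gives a $B$-invariant map $f\colon Z_I\to T$. We set $N_I=f^{-1}(1)$. The next statement is a weak form of the results of \cite{ww,trinh}, and we include a proof in our conventions.

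\begin{proposition}\label{prop:model}
If $H^*_{T,c}(N^\circ)$ vanishes in odd degrees, then $\HHH(\beta)$ vanishes in odd homological degrees.
\end{proposition}

\begin{proof}
We make three comparisons, all compatible with restriction to smaller $I$.

The map $Y_I\to X_I$ is an affine space bundle over an equivariant principal $T$-bundle. The Chern classes of the latter are, up to sign, the elements $\chi\otimes1-1\otimes\chi$ for weights $\chi$. The Leray spectral sequence thus has $E_2^{j,a}=B_I^j\otimes H^a_c(B)$, its differential is the Koszul differential, and $E_3=\HH_*(B_I)$. Now $E_2^{j,a}$ has weight $j+2a-2\dim B$. Hence later differentials vanish, and terms of the same total degree have distinct weights. We conclude that $\gr\, H^*_{T,c}(Y_I)\cong\HH_*(B_I)$.

The map $Z_I\to Y_I$ is a base change of the Grothendieck--Springer map, which is proper and generically finite between smooth varieties. The unit and trace of that map exhibit $H^*_{T,c}(Y_I)$ as a direct summand of $H^*_{T,c}(Z_I)$.

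Now stratify $Z_I$ by the $B$-orbit of $B'$. The stratum indexed by $w\in W$ is the product of an affine space with the locus where $B'=wBw^{-1}=U'T$. Writing $g=vt$ identifies this locus with
\[
T\times\{(x,v)\in X_I\times U'\mid \pi(x)=vB\},
\]
and $f$ becomes $w^{-1}(t)$. The second factor is an affine space bundle over $X_I\cap\pi^{-1}(U'B/B)$, so it is pure by Lemma~\ref{lem:cells}. Thus $N_I$ is pure. Moreover, the sheaves $R^jf_!\QQ$ for $f\colon E_m\times^TZ_I\to T$ vanish for odd $j$, and for even $j$ they are iterated extensions of constant variations of weight $j$. Pure polarizable Hodge modules are semisimple, so these sheaves are constant. The Leray spectral sequence of $f$ therefore has terms $H^a_c(T)\otimes H^j_{T,c}(N_I)$, of weight $2(a-r)+j$. Comparing weights as before gives
\[
\gr\, H^*_{T,c}(Z_I)\cong H^*_c(T)\otimes H^*_{T,c}(N_I).
\]

Altogether, the complex $\HH_*(F(\beta))$ is a direct summand of $H^*_c(T)\otimes C(N)$, with $H^*_c(T)$ placed in homological degree zero. Apply Lemma~\ref{lem:cube}.
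\end{proof}

For $\beta=\FT^k$ we use the concatenation of $2k$ reduced words for the longest element $w_0$. Then $X^\circ=Bw_0B\times^B\cdots\times^BBw_0B/B$ is the space of tuples $S=(S_1,\dots,S_{2k})\in(U\times U^-)^k$. The torus acts by conjugation, and $\pi(S)=S_1\cdots S_{2k}B$.

\begin{definition}
Let $\cS_k$ be the variety of triples $(S,t,B')$, with $S\in(U\times U^-)^k$ and $t\in T$, such that $S_1\cdots S_{2k}t$ lies in the unipotent radical of the Borel subgroup $B'$.
\end{definition}

The product map $(U\times U^-)^k\times T\to G$ is smooth, and $\cS_k$ is its fiber product with the Springer resolution of the unipotent variety. So $\cS_k$ is smooth of dimension $2kd$. On $N^\circ$ we can write $g=S_1\cdots S_{2k}tu$ with $u\in U$. Conjugating by $u$ and absorbing $u$ into $S_1$ gives a $T$-equivariant isomorphism
\begin{equation}\label{eq:N}
N^\circ\cong U\times\cS_k .
\end{equation}

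\section{Generalities on abelian covers of varieties with a torus action}

Let $X$ be a $T$-variety and let $\tau\colon X\to T$ be a $T$-invariant morphism. Pulling back $\exp(2\pi i\,\cdot)\colon\ft\to T$ gives a covering $\widetilde X\to X$ with group $L$. We want to know when the vanishing of odd cohomology descends from $\widetilde X$ to $X$.

Let $\fa$ be the augmentation ideal of $\QQ[L]$. We grade $R[L]=R\otimes\QQ[L]$ by placing $L$ in degree zero. The algebraic part of the answer is a comparison of fibers.

\begin{lemma}\label{lem:pencil}
Let $M$ be a finitely generated graded $R[L]$-module which is free over $R$, and let $\kappa\colon L\otimes\QQ\to R^2$ be an isomorphism. Suppose there is an $R$-linear operator $e$ of degree $2$ on $M$ with $e\lambda-\lambda e=\kappa(\lambda)\lambda$ for all $\lambda\in L$. Then $\Tor_i^{\QQ[L]}(M,\QQ[L]/\fa^m)=0$ for all $i,m\geq1$.
\end{lemma}

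\begin{proof}
By induction it is enough to treat $m=1$. Choose a basis $\lambda_1,\dots,\lambda_r$ of $L$, and put $x_j=\kappa(\lambda_j)$ and $y_j=\log\lambda_j$. The completion of $R[L]$ at $(x,\fa)$ is $A=\QQ[[x,y]]$. Let $\widehat M$ be the completion of $M$. The Tor groups are finitely generated graded $R$-modules, so they vanish if their completions do. We must therefore show that the Koszul complex $K(y;\widehat M)$ has no higher homology.

The operator $e$ extends to $\widehat M$ and satisfies $[e,y_j]=x_j$. Since $e$ raises degrees, $\exp(e/c)$ converges for $c\in\QQ^\times$. It is an automorphism of $\widehat M$ which intertwines $y_j$ with $y_j+x_j/c$. Thus
\[
K(y;\widehat M)\cong K_c:=K(x+cy;\widehat M)\qquad\text{for every }c\in\QQ^\times .
\]

The complexes $K_c$, including $K_0$, are the fibers of the complex $K=K(x+sy;\widehat M[s])$ of finitely generated $A[s]$-modules. Writing $H_i=H_i(K)$, we have exact sequences
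\[
0\to H_i/(s-c)H_i\to H_i(K_c)\to\ker\bigl(s-c\colon H_{i-1}\to H_{i-1}\bigr)\to0 .
\]
Let $i\geq1$. As $M$ is free over $R$ we have $H_i(K_0)=0$, and so $H_i/sH_i=0$. The finitely generated $\QQ[s]$-module $H_i/(x,y)H_i$ is therefore torsion. By Nakayama's lemma over $A$, the left hand term vanishes for all but finitely many $c$. So does the right hand term, because $H_{i-1}$ has finitely many associated primes and each contains $s-c$ for at most one $c$. Hence $H_i(K_c)=0$ for some $c\neq0$, as required.
\end{proof}

Let $\cL$ be the local system of free $\QQ[L]$-modules of rank one on $X$ given by the covering. We set
\[
M(X)=H^*_{T,c}(X,\cL)=H^*_{T,c}(\widetilde X).
\]
We regard $\Hom(L,R^2)=H^1(T)\otimes R^2$ as a subspace of $H^3_T(T)$, where $T$ acts trivially on itself.

\begin{proposition}\label{prop:descent}
Suppose that
\begin{enumerate}
\item $H^*_c(\widetilde X)$ vanishes in odd degrees, and
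\item $\tau^*\kappa=0$ in $H^3_T(X)$ for some isomorphism $\kappa\colon L\otimes\QQ\to R^2$.
\end{enumerate}
Then $M(X)$ is even, is free over $R$, and satisfies the conclusion of Lemma~\ref{lem:pencil}. Consequently $H^*_{T,c}(X,\cL/\fa^m\cL)=M(X)/\fa^mM(X)$, and in particular $H^*_{T,c}(X)$ is even.
\end{proposition}

\begin{proof}
The $\QQ[L]$-module $H^*_c(X,\cL)$ is finitely generated, since $X$ is the complement of a subcomplex in a finite simplicial complex. By (1) the spectral sequence $R\otimes H^*_c(\widetilde X)\Rightarrow M(X)$ degenerates. So $M(X)$ is even, free over $R$, and finitely generated over $R[L]$.

Consider the spectral sequence $H^a(L,H^b_T(\widetilde X))\Rightarrow H^{a+b}_T(X)$. By naturality with respect to $\tau$, the image of $\tau^*\kappa$ in $E_\infty^{1,2}$ is represented by the cocycle $\lambda\mapsto\kappa(\lambda)\cdot1$. No differential enters the column $a=1$, so (2) says that this cocycle is a coboundary. Thus there is a class $\omega\in H^2_T(\widetilde X)$ with $\omega-\lambda\omega=\kappa(\lambda)$ for all $\lambda$. The cup product with $\omega$ is an operator $e$ as in Lemma~\ref{lem:pencil}. The last assertion follows from the universal coefficient spectral sequence.
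\end{proof}

\begin{remark}
Condition (2) cannot be dropped. For $X=T$ with the trivial action, the cover $\ft$ has only even compactly supported cohomology, but $H^*_{T,c}(X)=R\otimes H^*_c(T)$ is not even.
\end{remark}

\section{Proof of the main theorem}

We now check the conditions of Proposition~\ref{prop:descent} for $\cS_k$ and the map $\tau(S,t,B')=t$. A point of $\widetilde\cS_k$ is a triple $(S,\Lambda,B')$ with $\Lambda\in\ft$ and $t=\exp(2\pi i\Lambda)$.

We need the classification of connections with regular semisimple leading term. The following is Boalch's theorem \cite{boalch02,boalch07,boalch14}, with the Stokes multipliers renumbered. Gauge transformations in its statement are required to equal $1$ at $\infty$.

\begin{theorem}[Boalch]\label{thm:stokes}
Let $k\geq1$ and let $\gamma\in\ft$ be regular. Consider germs at $z=\infty$ of connections $d-a\,dz/z$ with $a\in\gamma z^k+z^{k-1}\fg\{z^{-1}\}$. Each is formally gauge equivalent to exactly one connection with
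\[
a=\gamma z^k+\gamma_{k-1}z^{k-1}+\dots+\gamma_1z+\Lambda,\qquad\gamma_i,\Lambda\in\ft .
\]
Fix a generic direction and a branch of the logarithm, and replace $\gamma$ by a suitable $W$-conjugate. Then each germ has a canonical fundamental solution $\Phi$ in that direction and Stokes multipliers $S\in(U\times U^-)^k$ such that:
\begin{enumerate}
\item $\Phi$, $S$, $\Lambda$ and the $\gamma_i$ depend holomorphically on parameters and are compatible with holomorphic gauge transformations;
\item the monodromy of $\Phi$ is $S_1\cdots S_{2k}\exp(2\pi i\Lambda)$;
\item taking $(S,\Lambda,\gamma_1,\dots,\gamma_{k-1})$ is a bijection from the set of holomorphic gauge equivalence classes to $(U\times U^-)^k\times\ft^k$.
\end{enumerate}
\end{theorem}

Let $\cB$ be the stack of $G$-bundles on $\PP^1$ with a Borel reduction at $0$ and a trivialization of the fiber at $\infty$. It is smooth of dimension $d$. Let $\cM\to\cB$ classify connections on such a bundle which satisfy three conditions:
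\begin{itemize}
\item they are regular on $\CC^\times$;
\item they have at most a simple pole at $0$, with residue in the nilradical of the given Borel subalgebra;
\item they have leading term $\gamma z^k\,dz/z$ at $\infty$, as in the theorem.
\end{itemize}
We write $|\cM|$ for the set of isomorphism classes of complex points of $\cM$, with the quotient of the classical topology on a smooth atlas. Smooth morphisms are open, so this topology does not depend on the atlas, and locally closed substacks give locally closed subspaces.

\begin{lemma}\label{lem:rh}
There is a homeomorphism $\nu\colon|\cM|\to\widetilde\cS_k\times\ft^{k-1}$.
\end{lemma}

\begin{proof}
A logarithmic connection on a disc with nilpotent residue $n$ is carried to $d-n\,dz/z$ by a unique gauge transformation equal to $1$ at $0$, and this transformation is holomorphic in parameters. Consequently, extending a flat bundle over $0$ with the structure required in $\cM$ is the same as choosing a Borel subgroup whose unipotent radical contains the monodromy. Using $\Phi$, we view this as a Borel subgroup $B'$ of $G$. Together with Theorem~\ref{thm:stokes} this defines $\nu$, which is holomorphic on every chart. A germ at $\infty$ extends uniquely to a flat bundle on $\CC^\times$, so part (3) of that theorem and GAGA show that $\nu$ is bijective.

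It remains to see that $\nu$ is open. The target is a complex manifold of dimension
\[
D=2kd+(k-1)r=2d+(k-1)\dim G.
\]
Let $P\to\cB$ be smooth of relative dimension $h$, with $P$ affine, and put $Q=P\times_{\cB}\cM$. The allowed connections form a torsor under a vector bundle $\cV$ on $\PP^1\times P$. The sections of $\cV$ are the adjoint-valued one-forms with a pole of order at most $k$ at $\infty$ and at most a simple pole at $0$ with residue in the nilradical. On fibers $\chi(\cV)=(k-1)\dim G+d$. Represent the derived pushforward of $\cV$ by a map of vector bundles $\cV^0\to\cV^1$ on $P$. Then $Q$ is the preimage in $\cV^0$ of a section of $\cV^1$ representing the torsor. So at every point
\[
\dim Q\geq (h+d)+\chi(\cV)=h+D .
\]

On the other hand, $Q\to\cM$ has relative dimension $h$ and $\nu$ is injective, so the fibers of $\nu$ on $Q$ have dimension at most $h$. Cutting with $h$ general hypersurfaces through a given point of $Q$, we obtain an analytic germ of dimension at least $D$ on which $\nu$ is finite. Its image is an analytic germ of dimension at least $D$, and hence is a whole neighborhood in the target. Thus $\nu$ is open on each chart, and so on $|\cM|$.
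\end{proof}

\begin{lemma}\label{lem:strata}
The groups $H^*_c(|\cM|)$ vanish in odd degrees.
\end{lemma}

\begin{proof}
By the Birkhoff decomposition, bundles with a Borel reduction at $0$ are classified by $\lambda\in L$. The bundle indexed by $\lambda$ is trivial on $\CC$, with the standard reduction, and is glued at $\infty$ by $z^\lambda$. The stack of such bundles is an increasing union of open substacks with finitely many points, each point being locally closed. Let $\cM_\lambda\subseteq\cM$ be the corresponding strata. Compactly supported cohomology commutes with increasing open unions, so by the long exact sequences it is enough to treat each $|\cM_\lambda|$.

Choose a real coweight $\xi$ with $0<\alpha(\xi)<1$ for all positive roots $\alpha$, and put $\mu=\lambda+\xi$. Write $\fg_{>c}$ and $\fg_{\geq c}$ for the sums of the eigenspaces of $\mu$ with eigenvalues in the indicated range. No root takes an integer value on $\mu$, so $\fg_{\geq0}$ is the Lie algebra of a Borel subgroup $B_\mu$. In the frame at $\infty$, the connections with the required poles are the $d-a\,dz/z$ with
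\[
a=-\lambda+\sum_{i\leq k}a_iz^i,\qquad a_i\in\fg_{>-i}.
\]
The automorphism group $\Gamma$ of the bundle with its reduction has Lie algebra $\bigoplus_{j\geq0}z^{-j}\fg_{\geq j}$. Evaluation at $\infty$ maps $\Gamma$ onto $B_\mu$. The kernel $\Gamma_1$ is unipotent, and as a variety it is the product of the sets $\exp(z^{-j}\fg_{\geq j})$ for $j\geq1$. We have $|\cM_\lambda|=E/\Gamma$, where $E$ is the variety of pairs $(a,g)$ with $g\in G$ and $a_k=\Ad_g\gamma$.

Sending $(a,g)$ to $B_\mu g$ maps $E/\Gamma$ to
\[
\mathrm{Hess}=\{B_\mu g\in B_\mu\backslash G\mid\Ad_g\gamma\in\fg_{>-k}\}.
\]
This is a regular semisimple Hessenberg variety, so it is smooth, projective and paved by affine spaces \cite{dps}. We claim that $E/\Gamma\to\mathrm{Hess}$ is a holomorphic fiber bundle whose fibers are affine spaces. The lemma then follows from the Thom isomorphism.

Work over a small open subset of $\mathrm{Hess}$ and choose the representative $g$ holomorphically there. This fixes $a_k$ and leaves us to divide the space of lower coefficients by $\Gamma_1$. Since $k\geq1$, the element $\exp(z^{-j}v)$ adds $[v,a_k]$ to $a_{k-j}$ and does not change the higher coefficients. For $j\geq1$ the map
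\[
[-,a_k]\colon\fg_{\geq j}\to\fg_{>j-k}
\]
is injective, because $\fg_{\geq j}$ consists of nilpotent elements and $a_k$ is regular semisimple. After shrinking the open set, choose a fixed complement $C_j$ to its image for each $j$. Normalizing $a_{k-1},a_{k-2},\dots$ in turn shows that each $\Gamma_1$-orbit has exactly one point with $a_{k-j}\in C_j$ for all $j$, and that this point depends holomorphically on $(a,g)$. So over our open set the quotient is a product with $\bigoplus_jC_j$, as claimed.
\end{proof}

\begin{proposition}\label{prop:conditions}
The variety $\cS_k$ satisfies both conditions of Proposition~\ref{prop:descent}.
\end{proposition}

\begin{proof}
Condition (1) follows from Lemmas~\ref{lem:rh} and~\ref{lem:strata}.

For (2), recall that the Borel construction for the conjugation action of $G$ on itself is the free loop space of $BG$. Transgressing the class of the Killing form in $H^4(BG)$ gives a class $\eta\in H^3_T(G)$. On the free loop space $T\times BT$ of $BT$, transgression is the derivation sending a weight in $R^2$ to the same weight in $H^1(T)$. So $\kappa=\eta|_T$ is the differential of the Killing form, which is an isomorphism $L\otimes\QQ\to R^2$.

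Contracting each $S_j$ along $\exp(s\log S_j)$ gives an equivariant homotopy between the maps $\cS_k\to G$ given by $t$ and by $S_1\cdots S_{2k}t$. The second map factors through the Springer resolution, whose equivariant cohomology is even. Hence $\tau^*\kappa=0$.
\end{proof}

\begin{theorem}\label{thm:main}
For every Weyl group and every $k\geq1$, the homology $\HHH(\FT^k)$ vanishes in odd homological degrees.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:conditions} and~\ref{prop:descent}, $H^*_{T,c}(\cS_k)$ is even. By \eqref{eq:N} so is $H^*_{T,c}(N^\circ)$, and Proposition~\ref{prop:model} applies.
\end{proof}

\section{Symbolic powers}

In this section we compute the Hochschild degree zero part
\[
\mathbb{H}_k=H^*\bigl(\Hom_{R\otimes R}(R,F(\FT^k))\bigr).
\]
The reduction to rank one follows the pattern of \cite{gkm,kivinen}. Let $\cX$ be the variety of pairs $(S,t)\in(U\times U^-)^{k+1}\times T$ with $S_1\cdots S_{2k+2}t=1$. Set $\tau(S,t)=t$ and $M=M(\cX)$. The first lemma is a variant of the description of Richardson varieties in \cite{gl}.

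\begin{lemma}\label{lem:zero}
The part of $\mathbb{H}_k$ in homological degree $p$ and internal degree $j$ is $\gr_jH^{p+j}_{T,c}(\cX)$, compatibly with the action of $R$.
\end{lemma}

\begin{proof}
Let $\Omega_I$ be the open subset $X_I\cap\pi^{-1}(U^-B/B)$ of $X_I$. By Lemma~\ref{lem:cells} there is an exact sequence
\[
0\to H^*_{T,c}(\Omega_I)\to B_I\to H^*_T(X_I\setminus\Omega_I)\to0 .
\]
The last term is free over $R$, so it embeds in the cohomology of its fixed points. Thus the first term consists of the classes vanishing at all fixed points over $wB$ with $w\neq1$. At a fixed point over $wB$ the left and right actions of $R$ differ by $w$, so these are exactly the classes on which the two actions agree. That is, $H^*_{T,c}(\Omega_I)=\Hom_{R\otimes R}(R,B_I)$, and $\mathbb{H}_k=H^*(C(\Omega))$.

Now $\Omega^\circ$ consists of the $S\in(U\times U^-)^k$ with $(S_1\cdots S_{2k})^{-1}\in UU^-T$. Factoring this element as $S_{2k+1}S_{2k+2}t$ identifies $\Omega^\circ$ with $\cX$. Apply Lemma~\ref{lem:cube}.
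\end{proof}

\begin{lemma}\label{lem:summand}
The module $M$ is free over $R$, and $H^*_{T,c}(\cX,\cL/\fa^m\cL)=M/\fa^mM$ for all $m\geq1$.
\end{lemma}

\begin{proof}
The pushforward of $\QQ$ along the Springer resolution has the skyscraper $\QQ_1[-2d]$ as an equivariant direct summand. Indeed, the Gysin map of the fiber $G/B$ over $1$, followed by restriction to that fiber and integration, is multiplication by the self-intersection number $\pm|W|$. By base change, a shift of $M$ is a direct summand of the $R[L]$-module $M(\cS_{k+1})$. It therefore inherits freeness and the vanishing of Tor from Propositions~\ref{prop:conditions} and~\ref{prop:descent}.
\end{proof}

The variety $\cX$ is closed in $(U\times U^-)^{k+1}$, which is a representation of $T$ whose weights are roots. So it has a single fixed point, and $t=1$ there. On any invariant subset where a coordinate of weight $\alpha$ is invertible, the class $\alpha\in R^2$ vanishes. Put $\Delta=\prod_{\alpha>0}\alpha$. Stratifying by the first nonzero coordinate, we see that restriction to the fixed point
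\[
\rho\colon M\to R[L]
\]
becomes an isomorphism after inverting $\Delta$. As $M$ is free over $R$, the map $\rho$ is injective.

The logarithm identifies the $\fa$-adic completion of $\QQ[L]$ with the completion of $R^\vee$ at $R^\vee_+$. Below, completions are taken separately in each degree of $R$.

\begin{lemma}\label{lem:weights}
Suppose that $\rho(M)$ has the same completion as a bigraded ideal $I\subseteq R\otimes R^\vee$. Then $\mathbb{H}_k\cong I/R^\vee_+I$ as $R$-modules, with bidegree $(a,b)$ corresponding to homological degree $2b$ and internal degree $2a-2b$.
\end{lemma}

\begin{proof}
The local system $\cL/\fa^m\cL$ is pulled back from the canonical unipotent variation of mixed Hodge structure on $T$ based at $1$ \cite{hz}. The stalk of that variation at $1$ is $R^\vee/(R^\vee_+)^m$, which is the direct sum of its graded pieces, the piece of degree $b$ having weight $-2b$. By Lemma~\ref{lem:summand} we obtain morphisms of mixed Hodge structures
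\[
H^*_{T,c}(\cX)=I/R_+^\vee I\ \twoheadleftarrow\ I/(R_+^\vee)^mI\ \longrightarrow\ R\otimes R^\vee/(R_+^\vee)^m .
\]
Fix a cohomological degree $2a$. For large $m$ the kernel of the right hand map is contained in that of the left hand one. Thus $H^{2a}_{T,c}(\cX)$ is a quotient of a substructure of the right hand term. By strictness, the elements of bidegree $(a,b)$ account for its part of weight $2a-2b$. Now use Lemma~\ref{lem:zero}.
\end{proof}

\begin{lemma}\label{lem:rankone}
If $G=\mathrm{SL}_2$, then $\rho(M)$ has the same completion as $\alpha^k(\alpha,\alpha^\vee)^k$.
\end{lemma}

\begin{proof}
In each degree of $R$ the completion of $\rho(M)$ is an ideal of $\QQ[[\alpha^\vee]]$. So it is the completion of a monomial ideal $I$, and Lemma~\ref{lem:weights} applies.

The complex $F_s^{\otimes2k}$ is homotopy equivalent to one with a copy of $R\otimes_{R^s}R$ generated in degree $2(2k-1-p)$ in each position $0\leq p<2k$, and with $R$ in position $2k$ \cite{khovanov}. Read from the right, its differentials are the multiplication map and then alternately $\alpha\otimes1-1\otimes\alpha$ and $\alpha\otimes1+1\otimes\alpha$. The module $\Hom_{R\otimes R}(R,R\otimes_{R^s}R)$ is free on $\alpha\otimes1+1\otimes\alpha$. Hence $\mathbb{H}_k$ is the cohomology of
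\[
R\xrightarrow{0}R\xrightarrow{2\alpha}R\xrightarrow{0}\cdots\xrightarrow{0}R\xrightarrow{2\alpha}R,
\]
where the $p$th term is generated in degree $4k-2p$. It follows that $I/\alpha^\vee I$ has a basis consisting of the $\alpha^a$ with $a\geq2k$ and the $\alpha^{2k-b}(\alpha^\vee)^b$ with $1\leq b\leq k$. These monomials generate $\alpha^k(\alpha,\alpha^\vee)^k$.
\end{proof}

\begin{theorem}\label{thm:ideal}
For every Weyl group and every $k\geq1$ there is an isomorphism of $R$-modules $\mathbb{H}_k\cong J^{(k)}/R^\vee_+J^{(k)}$. Bidegree $(a,b)$ corresponds to homological degree $2b$ and internal degree $2(kd+a-b)$.
\end{theorem}

\begin{proof}
For a positive root $\alpha$ put $\Delta_\alpha=\Delta/\alpha$. Let $\cX_\alpha\subseteq\cX$ be the locus where each $S_j$ lies in the root subgroup of $\alpha$ or $-\alpha$. This is a copy of the variety $\cX$ for $\mathrm{SL}_2$. On it $T$ acts through $\alpha$, and $\tau$ factors through $\alpha^\vee$. So $M(\cX_\alpha)$ is obtained from the module for $\mathrm{SL}_2$ by the flat base change $\QQ[\alpha][\mathbb{Z}\alpha^\vee]\to R[L]$.

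In particular, $M(\cX_\alpha)$ restricts isomorphically onto an ideal $I_\alpha\subseteq R[L]$ containing a power of $\alpha$. The quotient $R[L]/I_\alpha$ has a finite filtration by modules which are free over $R/(\alpha)$, so $\Delta_\alpha$ is a nonzerodivisor on it. The localization argument used for $\rho$ shows that $M\to M(\cX_\alpha)$ is an isomorphism after inverting $\Delta_\alpha$. Since $M$ is free over $R$ and the $\Delta_\alpha$ have no common factor, we get
\[
\rho(M)=\bigcap_{\alpha>0}\rho(M)[\Delta_\alpha^{-1}]
=R[L]\cap\bigcap_{\alpha>0}I_\alpha[\Delta_\alpha^{-1}]=\bigcap_{\alpha>0}I_\alpha .
\]
Completion commutes with finite intersections. By Lemma~\ref{lem:rankone}, the ideal $\rho(M)$ thus has the same completion as
\[
\bigcap_{\alpha>0}\alpha^k(\alpha,\alpha^\vee)^k=\Delta^kJ^{(k)} .
\]
This equality holds because the positive roots are pairwise coprime and $\Delta_\alpha$ is a nonzerodivisor modulo $(\alpha,\alpha^\vee)^k$. Lemma~\ref{lem:weights} completes the proof.
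\end{proof}

Let $P_k(q,t)$ be the Poincar\'e series of $\mathbb{H}_k$, where bidegree $(a,b)$ is recorded by $q^at^b$. The theorem has the following numerical consequence.

\begin{corollary}\label{cor:symmetry}
The series $P_k(q,t)/(1-t)^r$ is the Hilbert series of $J^{(k)}$. In particular, it is symmetric in $q$ and $t$.
\end{corollary}

\begin{proof}
The vanishing of Tor in the proof of Lemma~\ref{lem:summand} passes to completions, so $J^{(k)}$ is free over $R^\vee$. An invariant form exchanges $R$ and $R^\vee$ and sends each root to a multiple of its coroot, so it preserves $J^{(k)}$.
\end{proof}

\begin{example}
Let $W$ be of type $A_2$, $B_2$ or $G_2$, so that $d=3$, $4$ or $6$, and take $k=1$. Identify $\ft$ with its dual. A polynomial $f(u,v)$ of bidegree $(a,b)$ lies in $J^{(1)}$ exactly when the binary form $f(u,u)$ vanishes on the $d$ reflection lines. Hence
\[
\dim J^{(1)}_{a,b}=(a+1)(b+1)-\min(a+b+1,d),
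\]
and Corollary~\ref{cor:symmetry} gives
\[
P_1(q,t)=\frac{q^d}{(1-q)^2}+t\Bigl(\sum_{a=1}^{d-2}aq^a+\frac{d\,q^{d-1}}{1-q}\Bigr)+\sum_{b=2}^dq^{d-b}t^b .
\]
For $d=3$ this is, up to normalization, the series of the $(3,3)$ torus link found in \cite{eh}.
\end{example}

\section{Towards other braids}\label{sec:towards}

For symmetric groups parity holds for all positive torus links, which are the closures of the powers of a Coxeter braid. This suggests the following question, which we do not answer.

\begin{question}
For which positive braids $\beta$, some power of which is a power of $\FT$, is $\HHH(\beta)$ concentrated in homological degrees of one parity? Do Theorems~\ref{thm:main} and~\ref{thm:ideal} hold for the Coxeter groups $H_3$ and $H_4$?
\end{question}

The proof of Proposition~\ref{prop:model} applies to every positive braid, and \cite{bbamy} provides spaces of connections for the braids in the question. One would need a ramified version of Lemma~\ref{lem:rh}, together with control of the more general Hessenberg varieties of \cite{gkm-purity}. For $H_3$ and $H_4$ there is no group $G$, and a different argument is required. Our last example shows that positivity cannot be omitted.

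\begin{example}
Let $W$ have rank one. Up to internal shifts, $F(\FT^{-1})$ is homotopy equivalent to the complex $R\to R\otimes_{R^s}R\to R\otimes_{R^s}R$ in degrees $-2$, $-1$ and $0$, with differentials given by $\alpha\otimes1+1\otimes\alpha$ and $\alpha\otimes1-1\otimes\alpha$. Applying $\HH_0$ gives
\[
R\xrightarrow{2\alpha}R\xrightarrow{0}R,
\]
which has cohomology in degrees $-1$ and $0$.
\end{example}

\end{document}
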